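\documentclass[prb,onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathsf{E}}
\newcommand{\SG}{\chi_{\rm SG}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ssum}{\sideset{}{^*}\sum}

\begin{document}

\title{Critical window of the de Almeida-Thouless instability in random regular graphs of large connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite size scaling exponents of the spin glass susceptibility $\SG$ for the $\pm J$ model on random regular graphs in a nonzero field. The connectivity is large, but independent of the number of spins $N$. Let $\tau$ be the stability parameter of the Bethe tree, which vanishes linearly on the de Almeida-Thouless (AT) line. We prove that $\SG$ lies between two constant multiples of $1/(|\tau|+N^{-1/3})$, both near the line on its stable side and throughout the window $|\tau|=O(N^{-1/3})$. In particular, $\SG$ is of order $N^{1/3}$ on the line. Simulations in a field had been inconsistent with these exponents. The proof makes no assumption about the Hessian spectrum. It rests on a sum rule for a system in which a small fraction of the spins is pinned.
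\end{abstract}

\maketitle

\section{Introduction}
In mean field spin glasses, the replica symmetric (RS) phase ends at the de Almeida-Thouless (AT) line \cite{dAT}, where the spin glass susceptibility $\SG$ diverges. For the Sherrington-Kirkpatrick (SK) model, much of this picture has recently been proved. Lopatto showed that the RS free energy is exact up to the line \cite{Lopatto}. Kusuoka and Nakajima computed the limit of $\SG$ on compact subsets of the strictly stable region \cite{KN}. At the critical point in zero field, Du and Huang established that the overlap has scale $N^{-1/3}$ and found its limiting law \cite{DH}. These results do not give the size of $\SG$ on the line in a nonzero field, and none of them concerns finite connectivity.

On random sparse networks, the line is predicted by a calculation on the Bethe tree \cite{MP,Jorg,TRK}, which has recently been expanded at large connectivity \cite{DNR}. The $1/N$ corrections to the Bethe solution diverge on the line \cite{Lucibello}. Cubic replica field theory suggests that the divergence is rounded according to $\SG=N^{1/3}F(N^{1/3}t)$, where $t$ is the reduced temperature \cite{Aspelmeier}.

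Takahashi, Ricci-Tersenghi and Kabashima examined this relation on random regular graphs \cite{TRK}. They assumed that the density of Hessian eigenvalues vanishes with an exponent $\gamma$ at its lower edge, and argued phenomenologically that $\SG=N^\omega F(N^\omega t)$ with $\omega=(1-\gamma)/(1+\gamma)$. Their simulations supported $\omega=1/3$ in zero field. In a field, their argument left $\gamma$ undetermined, and no value of $\omega$ collapsed the data. They attributed this to strong corrections, but the asymptotic exponents remained unverified.

In this paper, we prove that the exponents are $1/3$ in a field when the connectivity is a sufficiently large constant. The bounds are uniform in the distance $\tau$ from the AT line of the Bethe tree, so they also cover the crossover from $\SG\asymp1/\tau$ to $\SG\asymp N^{1/3}$. This cannot be inferred from a comparison with the SK model. The two AT lines are displaced by an amount independent of $N$, whereas the window has width $N^{-1/3}$. We therefore treat the linear term of the cavity equations exactly, and use large connectivity to control the remaining terms.

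We build on Talagrand's cavity interpolation \cite{Talagrand} and on the pinning of spins, which is familiar from inference and sparse graphs \cite{pinning}. The cubic couplings $w_1,w_2$ and the vanishing of sums over a replica index are known from replica field theory \cite{BR,PR}. We combine these ingredients into a differential inequality in the pinned fraction, which plays the role of the auxiliary field of Aizenman and Barsky in percolation \cite{AB}.

Section II defines the model. Section III treats the infinite tree and then states the result for finite graphs. Section IV develops the cavity estimates, and Section V derives the two bounds from them. Section VI is a summary.

\section{Model definition}
Take a uniformly random simple $C$-regular graph on $N$ nodes, with $NC$ even, and independent symmetric couplings $J_{ij}=\pm1$. The Ising spins have Hamiltonian
\begin{equation}
{\cal H}=-\sum_{(ij)}J_{ij}S_iS_j-H\sum_iS_i .
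\end{equation}
Thermal averages at inverse temperature $\beta$ are written $\langle\cdots\rangle$. The combined thermal and disorder average is $\nu(\cdots)$, with associated norms $\|\cdot\|_p$. We set
\[
\chi_{ij}=\langle S_iS_j\rangle-\langle S_i\rangle\langle S_j\rangle,\qquad
\SG=\frac1N\nu(\tr\chi^2),\qquad R_{ab}=\frac1N\sum_iS_i^aS_i^b ,
\]
where $a,b$ label real replicas. Our parameters are
\[
\theta=\tanh\beta,\qquad \kappa=\theta\sqrt{C-1},\qquad h=\beta H .
\]

The limit $C\to\infty$ at fixed $(\kappa,h)$ is the SK model at inverse temperature $\kappa$. Let $\mu=\tanh Y$, where $Y$ is Gaussian with mean $h>0$ and variance $\kappa^2q$, and $q$ is the unique solution of $q=\E\mu^2$ \cite{Talagrand}. The AT line of the SK model is
\begin{equation}
\alpha(\kappa,h)\equiv\kappa^2\,\E(1-\mu^2)^2=1 .
\end{equation}

We fix an arbitrary point $(\kappa_0,h_0)$ of this line with $h_0>0$. From now on $q$, $Y$ and $\mu$ refer to this point, and $(\kappa,h)$ ranges over a small neighborhood ${\cal U}$ of it. Positive constants $K$ and $c$ depend only on $(\kappa_0,h_0)$ and may change from line to line. Constants in $O(\cdots)$ may also depend on $C$. A quantity is $o(1)$ if it can be made arbitrarily small, uniformly in $N$, by shrinking ${\cal U}$ and then increasing $C$.

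\section{de Almeida-Thouless instability}
\subsection{Infinitely large systems}
On the tree, the law $\pi$ of the cavity magnetization solves
\begin{equation}
x\stackrel{d}{=}\tanh\Big[h+\sum_{i=1}^{C-1}\tanh^{-1}(\theta J_ix_i)\Big],
\label{cavity}
\end{equation}
with independent $x_i\sim\pi$ and independent signs $J_i$. We write $q_k=\E x^k$. A solution exists by Schauder's theorem. By the central limit theorem and the uniqueness of $q$, the field in brackets is within $o(1)$ of $Y$ in law, for any solution.

Let $r$ be the right-hand side of Eq.~(\ref{cavity}) with $C-2$ terms. One step along a path of the tree is the random map
\[
f(x)=\frac{r+\theta Jx}{z(x)},\qquad z(x)=1+\theta Jrx ,
\]
which satisfies
\begin{equation}
z(x)z(x')\,[f(x')-f(x)]=\theta J(1-r^2)(x'-x).
\label{mobius}
\end{equation}
The mean square derivative of $G$ successive steps decays as $e^{-\Psi G}$. We define
\begin{equation}
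\tau=1-(C-1)e^{-\Psi}.
\end{equation}
The AT condition of Ref.~\onlinecite{TRK} is $\tau=0$, and the susceptibility of the tree diverges as $1/\tau$.

We need an eigenfunction in two variables. Fix a large constant $\rho$, to be specified in Sec.~\ref{multi}. On bounded analytic functions on $|x|,|x'|<\rho$, define
\begin{equation}
({\cal L}g)(x,x')=\kappa^2\,\E\,\frac{(1-r^2)^2\,g(f(x),f(x'))}{z(x)^3z(x')} .
\label{operator}
\end{equation}
Since $|f(x)-r|\le K\theta$, Cauchy's estimate shows that ${\cal L}$ is within $K\theta$ in norm of the rank one operator $g\mapsto\kappa^2\E(1-r^2)^2g(r,r)$. It therefore has a simple real eigenvalue $1+o(1)$, with an eigenfunction close to $1$. On the diagonal, Eq.~(\ref{operator}) reads $(C-1)\E[f'(x)^2g(f(x),f(x))]$. The eigenfunction is positive for $x\in[-1,1]$, so iteration identifies the eigenvalue:
\begin{equation}
{\cal L}g=(1-\tau)g,\qquad \sup|g-1|\le K\theta .
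\label{eigen}
\end{equation}

Let us check that $\pi$ is unique and that $\tau$ vanishes linearly. Take solutions at two points of ${\cal U}$, denote differences by $\Delta$, and put $\mathsf d=|\Delta\kappa|+|\Delta h|+\sup_k|\Delta q_k|$. Let $\Phi(y)$ be analytic and bounded by $1$ in the strip $|{\rm Im}\,y|<\pi/4$. Exchange the terms of the field in Eq.~(\ref{cavity}) one at a time, expanding in $\theta J_ix_i$. Odd powers average to zero, and powers four and higher contribute at most $K\mathsf d/C$ in total. Hence
\begin{equation}
\Delta\E\Phi=\E\Phi'(Y)\,\Delta h+\tfrac12\E\Phi''(Y)\,\Delta(\kappa^2q_2)+o(\mathsf d).
\label{response}
\end{equation}
The choice $\Phi=\tanh^k$ gives $\mathsf d\le K(|\Delta\kappa|+|\Delta h|+|\Delta q_2|)$. For $k=2$ we can solve for $\Delta q_2$, because
\[
1-\tfrac12\kappa_0^2\,\E(\tanh^2)''(Y)=2\kappa_0^2\,\E\mu^2(1-\mu^2)>0 .
\]
Thus $\mathsf d\le K(|\Delta\kappa|+|\Delta h|)$, which proves uniqueness, and $\Delta q_2$ obeys the linearized SK equation up to $o(\mathsf d)$.

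Equation (\ref{response}) also applies to the average over $r$ in Eq.~(\ref{operator}). The explicit dependence of the integrand on $\theta$ contributes only $K|\Delta\theta|=o(\mathsf d)$. Perturbation of the simple eigenvalue then gives
\[
\Delta\tau=-\nabla\alpha(\kappa_0,h_0)\cdot(\Delta\kappa,\Delta h)+o(|\Delta\kappa|+|\Delta h|).
\]
The gradient is nonzero, since at fixed variance $v=\kappa^2q$ the quantity $\alpha=v\,\E(1-\mu^2)^2/\E\mu^2$ has a strictly negative derivative in $h>0$. Moreover, $\tau\to1-\alpha$ as $C\to\infty$. For large $C$ the curve $\tau=0$ therefore passes through ${\cal U}$, and near it $|\tau|$ is comparable to the distance from the curve.

\subsection{Finite systems}
Our result is the following. {\em For every point $(\kappa_0,h_0)$ of the SK line with $h_0>0$, there are a neighborhood ${\cal U}$ and an integer $C_0$ such that, for each fixed $C\ge C_0$,
\begin{equation}
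\frac{K_C^{-1}}{|\tau|+N^{-1/3}}\;\le\;\SG\;\le\;\frac{K_C}{|\tau|+N^{-1/3}}+K_C\,N\tau_-^2
\label{main}
\end{equation}
for all $N$ and all $(\kappa,h)\in{\cal U}$. Here $\tau_-=\max(-\tau,0)$, and $K_C$ depends only on $C$ and $(\kappa_0,h_0)$. The same bounds hold for $N\nu((R_{12}-\hat q)^2)$, where $\hat q$ is the mean square magnetization of the Bethe solution.}

Equation (\ref{main}) has three consequences. First, as a function of $u=N^{1/3}\tau$, the rescaled susceptibility $N^{-1/3}\SG$ stays between constant multiples of $(1+|u|)^{-1}$ and $(1+|u|)^{-1}+u_-^2$. This fixes the exponents on both axes of a scaling plot. Second, the overlap concentrates at its Bethe value up to and including the line, where its fluctuations are of exact order $N^{-1/3}$. Third, the smallest eigenvalue $\lambda_1$ of the Hessian $\chi^{-1}$ satisfies $\nu(\lambda_1^{-2})\le N\SG=O(N^{4/3})$ in the window.

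Since local fields are bounded at fixed $C$, the diagonal terms keep $\SG$ above a positive constant. We may therefore assume in the proof that $N$ is large.

\section{Cavity analysis of finite graphs}
\subsection{Macroscopic fluctuations}
We use the following results of Lopatto at the point $(\kappa_0,h_0)$ (Theorem 1.1 and Sec.~5 of Ref.~\onlinecite{Lopatto}). The limit of $N^{-1}\E\ln Z$ in the SK model is
\[
\Phi_{\rm RS}=\ln2+\E\ln\cosh Y+\kappa_0^2(1-q)^2/4 .
\]
Next, let $d\mu_u=\kappa_0(1-\mu_u^2)\,dW_u$ for $u\in[q,1]$, where $W$ is a Brownian motion and $\mu_q=\mu$. Equivalently, $\mu_u$ has the law of $\tanh(Y+\zeta)$, where the centered Gaussian $\zeta$ of variance $\kappa_0^2(u-q)$ is reweighted by $\cosh(Y+\zeta)$ at fixed $Y$. Since $\kappa_0^2(1-q)>\alpha=1$, his estimate for that case gives
\begin{equation}
\frac{d}{du}\E\mu_u^2=\kappa_0^2\,\E(1-\mu_u^2)^2\le e^{-\kappa_0^2(u-q)/2}.
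\label{lop}
\end{equation}
Thus $\E\mu_u^2<u$ for $u>q$. Equality holds in Eq.~(\ref{lop}) at $u=q$, and comparing derivatives there by It\^o's formula yields
\begin{equation}
w_1-w_2\ge\frac1{4\kappa_0^2},\qquad w_1\equiv\E(1-\mu^2)^3,\qquad w_2\equiv2\,\E\mu^2(1-\mu^2)^2>0 .
\label{w}
\end{equation}

We also use the Guerra-Talagrand bound \cite{Talagrand,Chen}, with the parameters chosen as in Ref.~\onlinecite{KN}. For $u\in[-1,1]$, let $\iota$ be its sign and $v=\max(|u|,q)$. Let $Y_1,Y_2$ be jointly Gaussian copies of $Y$ with covariance $\iota\kappa_0^2\min(|u|,q)$. Put $Y_1'=Y_1+\zeta$ and $Y_2'=Y_2+\iota\zeta$, where $\zeta$ is an independent centered Gaussian of variance $\kappa_0^2(v-q)$. For every real $\lambda$, the free energy per spin of two SK replicas constrained to $R_{12}=u$ is at most
\begin{align*}
&2\,\E\ln\E_\zeta\big[\cosh Y_1'\cosh Y_2'\cosh\lambda+\sinh Y_1'\sinh Y_2'\sinh\lambda\big]^{1/2}\\
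&\qquad+2\ln2-\lambda u+\kappa_0^2(1-v)-\tfrac12\kappa_0^2(1-q^2).
\end{align*}

For $u<-q$, its value at $\lambda=0$ is below $2\Phi_{\rm RS}$ by the Cauchy-Schwarz inequality, which is strict because $h_0\ne0$. For $u\ge-q$, that value equals $2\Phi_{\rm RS}$, but the slope in $\lambda$ is nonzero unless $u=q$. Indeed, for $u>q$ the slope is $\E\mu_u^2-u<0$. For $|u|\le q$ it is $\E\tanh Y_1\tanh Y_2-u$. This vanishes at $u=q$, and its derivative for $|u|<q$ is $\kappa_0^2\,\E(\cosh Y_1\cosh Y_2)^{-2}-1<0$. By compactness, for each $\delta>0$ the constraint $|R_{12}-q|\ge\delta$ costs a positive free energy per spin. The cost persists in a neighborhood of $(\kappa_0,h_0)$, since these free energies are uniformly Lipschitz in the parameters.

We transfer this gap to the graph as in Refs.~\onlinecite{GT,DMS}. With or without the constraint, adding an edge $(ij)$ of independent sign changes the mean logarithm of the two-replica partition function by $\frac12\beta^2{\rm Var}(S_i^1S_j^1+S_i^2S_j^2)$, up to $K\beta^4$. Averaged over $i,j$, this is the expression given by Gaussian integration by parts in the SK model. Interpolating between the SK model and $NC/2$ independent edges thus costs at most $KC\beta^4\le K/C$ per spin as $N\to\infty$. Reassigning excess half-edges at random to deficient nodes produces the $C$-regular pairing model. This alters at most $KN\sqrt C$ edges on average, and costs at most $K/\sqrt C$ per spin.

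The gap therefore survives for large $C$. A switch of two edges, or a change of one sign, has a bounded effect on both logarithms. By Azuma's inequality, half of the gap is present except with exponentially small probability. Finally, the pairing is simple with a probability bounded below at fixed $C$ \cite{Wormald}. We conclude that, for any $\delta>0$, small ${\cal U}$ and large $C$,
\begin{equation}
\nu(|R_{12}-q|\ge\delta)=O(e^{-c_CN}),\qquad c_C>0.
\label{tail}
\end{equation}

\subsection{Pinning and replica sums}
Put each node independently in a set $P$ with probability $s\le N^{-1/2}$, and include $P$ in the disorder. We write $\varepsilon=s+1/N$. All estimates below are uniform in $s$. Let $\langle\cdots\rangle'$ be the thermal average conditional on the spins in $P$.

Replicas now come in independent {\em blocks}. For each block we draw a pattern on $P$ from the Gibbs measure, and then draw its replicas independently given that pattern. The labels $1,1',1'',\ldots$ belong to one block, and $1,2,3,\ldots$ to different blocks. The joint law of replicas from different blocks does not depend on $s$.

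Equation (\ref{tail}) also holds for $R_{11'}$. To see this, let $p(y)$ be the probability of the pattern $y$, and $p_y$ the conditional probability of the event for two replicas with that pattern. Then
\[
\sum_yp(y)p_y\le2^{|P|/2}\Big[\sum_yp(y)^2p_y\Big]^{1/2}.
\]
The bracket is at most the probability of the event for two independent replicas, and the mean of $2^{|P|}$ is at most $e^{\sqrt N}$. We set
\[
\phi_{ab}=R_{ab}-\hat q,\qquad M_p=\max(\|\phi_{11'}\|_p,\|\phi_{12}\|_p),\qquad M=M_2 ,
\]
and write $\simeq$ for equality up to $o(M^2)+O(\varepsilon)$. Since $\hat q=q+o(1)$ and $\delta$ is arbitrary, we have shown that
\begin{equation}
M_3^3\simeq0 .
\label{cubic}
\end{equation}

Suppose for a moment that there are $n_0$ blocks of $n_1$ replicas each. By exchangeability, the sum of an average over finitely many replica indices is a polynomial in $(n_0,n_1)$. We {\em define} $\sum^*$ as the value of this polynomial at $(n_0,n_1)=(0,1)$. Such sums can be split and reordered like ordinary finite sums, and $\sum_a^*1=0$.

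Let $F$ depend on $n$ replicas. Multiplying the Boltzmann weight by $1+w(S)$, with $|w|<1/3$, changes $\langle F\rangle$ into
\begin{equation}
\ssum_U\Big\langle F\prod_{a\in U}w(S^a)\Big\rangle ,
\label{tilt}
\end{equation}
where $U$ runs over finite sets of replicas. To prove this, suppose that the replicas of $F$ occupy $k$ blocks $B$, with $|B|$ of them in block $B$. For large integers $n_0,n_1$, the sum over all $U$ is
\[
\Big\langle F\prod_{a\ {\rm in}\ F}[1+w(S^a)]\prod_B\big(\langle1+w\rangle'_B\big)^{n_1-|B|}\Big\rangle\,
\big\langle(\langle1+w\rangle')^{n_1}\big\rangle^{n_0-k}.
\]
Each order in $w$ is a polynomial in $(n_0,n_1)$, and at $(0,1)$ the expression is exactly the reweighted average. The same formula shows that the terms with $|U|=l$ have total absolute weight at most the coefficient of $y^l$ in $[(1+y)/(1-y)]^n$. Taking $y=1/3$ bounds this weight by
\begin{equation}
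2^n3^l .
\label{weight}
\end{equation}

\subsection{Cavities}
A {\em cavity system of order $j$} consists of a bulk and $j$ outer nodes. The bulk is a uniformly random simple graph on $N-j$ nodes, with random signs and pins. In it, $jC$ labeled nodes at random positions, the cavities, have degree $C-1$, and the others have degree $C$. Each outer node is unpinned and has links to $C$ cavities of its own. A link may be present, absent, or replaced by a factor $1+\theta JxS$ acting on the outer spin, with independent $J$ and $x\sim\pi$. The states of the links are independent of the bulk. A cavity is {\em free} if its link is not present. With all links present, the system agrees with the original model up to $O(4^j\varepsilon)$ in total variation.

Overlap moments are comparable in all these systems. Summing over an outer spin multiplies the weight of the other spins by the hyperbolic cosine $\psi$ of its local field. We have $\psi\ge1$, and since $C\beta^2\le K$, the average of $\psi^2$ over the disorder of the links is at most $K$ for every configuration. The density for two replicas is $\psi(S^a)\psi(S^b)$ divided by $\langle\psi\rangle^2$ or by $\langle\psi\rangle\langle\psi\rangle'$. By the Cauchy-Schwarz and Jensen inequalities, its average lies between $1/K$ and $K$. Hence, at order $j$,
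\begin{equation}
\|\phi_{ab}\|_p\le K_0^j\,[M_p+O(\varepsilon^{1/p})],\qquad p=2,3,
\label{compare}
\end{equation}
with $K_0$ independent of $C$.

Let $G$ be a function of a coupling $J_{kl}$ and of the spins $S_k,S_l$ in $n$ replicas. Its {\em fluctuation} $\eta_G$ is its average over the directed edges $(k,l)$ of the bulk, minus $\E_{\rm RS}G$. Under $\E_{\rm RS}$, we draw $J$ and $x_k,x_l\sim\pi$ independently, and then draw independent replicas of a dimer with weight $(1+x_kS_k)(1+x_lS_l)(1+\theta JS_kS_l)$. For a set $V$ of replicas, put
\[
S_i^V=\prod_{a\in V}S_i^a,\qquad \xi_i^V=S_i^V-q_{|V|},
\]
and let $\phi_V$ be the fluctuation of $S_k^V$. For $V=\{a,b\}$ this agrees with $\phi_{ab}$ up to $O(j/N)$.

The first of our two operations moves a free cavity $i$. Choose a random directed bulk edge $(k,l)$, replace it by $(i,l)$ with the same sign, and give the cavity label to $k$. We exclude the choices for which $k$ is a cavity, or $l$ equals or neighbors $i$; they have probability $O(j/N)$. On the remaining choices the move is an involution, so it preserves the uniform law. It multiplies the Boltzmann weight by $1+w$, where
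\[
w=\frac{\theta J_{kl}S_l(S_i-S_k)}{1+\theta J_{kl}S_kS_l},\qquad|w|\le3\theta .
\]
Suppose that $F$ is bounded, does not involve the position of this cavity, and changes by $O(1/N)$ when an edge is moved. Then Eq.~(\ref{tilt}) gives
\begin{equation}
\nu(F\xi_i^V)=\nu(F\phi_V)+\ssum_{U\ne\emptyset}\nu(F\eta_{U,V})+O(j/N),
\label{move}
\end{equation}
where $\eta_{U,V}$ is the fluctuation of $\xi_k^V\prod_{a\in U}w(S^a)$ at fixed $S_i$. The subtracted RS averages sum to zero. Indeed, read Eq.~(\ref{tilt}) backwards for the system together with an independent dimer. The factor $1+w$ cancels the bond of the dimer. It leaves $S_k$ isolated with magnetization $x_k\sim\pi$, so that $\xi_k^V$ has mean zero and is independent of $F$.

The second operation decouples an outer node, which we call $0$, from its cavities $1,\ldots,C$. Under $\nu_t$, the link to cavity $C$ is absent, and each other link is independently present with probability $t$ and replaced otherwise. At $t=0$, the spin $S_0$ is isolated and its magnetization has law $\pi$. At $t=1$, only the edge $(0,C)$ is missing. Applying Eq.~(\ref{tilt}) to a present and to a replaced link, and averaging over its sign, we obtain
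\begin{equation}
\frac{d^k}{dt^k}\nu_t(F)=\sum_{i_1,\ldots,i_k}\ \ssum_{U_1,\ldots,U_k}
\nu_t^{i_1\cdots i_k}\Big(F\prod_{l=1}^k\theta^{|U_l|}S_0^{U_l}\xi_{i_l}^{U_l}\Big).
\label{deriv}
\end{equation}
The indices $i_l<C$ are distinct, the sets $U_l$ are nonempty and of even size, and the superscripts mark links that are made absent.

\subsection{Multi-overlaps}
\label{multi}
We now show that the overlap controls all other fluctuations. For $p=2,3$, put
\[
{\cal E}_p=\sup L^{-n-j}\|\eta_G\|_p,\qquad L=\max(32,K_0).
\]
The supremum is over all systems of order $j\le\sqrt N$ and all $|G|\le1$ depending on $n$ replicas, for any $n$ and any arrangement in blocks. It is at most $2$. We claim that
\begin{equation}
{\cal E}_p\le KM_p+O(\varepsilon^{1/p}).
\label{Ep}
\end{equation}
By summing over the $2^{|U|}$ values of the spins $S_i^a$, we first note that the terms in Eq.~(\ref{move}) obey
\begin{equation}
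\|\eta_{U,V}\|_p\le2(6\theta)^{|U|}L^{|U|+|V|+j}{\cal E}_p .
\label{etaUV}
\end{equation}

Take $F=|\eta_G|^{p-1}{\rm sgn}\,\eta_G$, so that $\|\eta_G\|_p^p=\nu(F\eta_G)$. Represent the edge average in the last factor by one random directed edge $(0,C)$, and regard $0$ as a new outer node. Up to an error $O(4^j\varepsilon)$, this gives a system of order $j+1$, with $F$ computed from its bulk. Equation (\ref{tilt}) for the edge $(0,C)$ gives
\[
\|\eta_G\|_p^p=\ssum_U\theta^{|U|}\nu_1(FG_U)+O(4^j\varepsilon),\qquad
G_U=\E_J\big[(G-\E_{\rm RS}G)J^{|U|}S_0^US_C^U\big].
\]
Expand $G_U$ into at most $4^{n'}$ monomials $S_0^VS_C^W$, where $n'=n+|U|$; the coefficients are bounded by $2$. If each monomial is replaced by $q_{|V|}q_{|W|}$, the sum over $U$ vanishes, by Eq.~(\ref{tilt}) for the dimer. We may therefore replace each monomial by
\[
S_0^VS_C^W-q_{|V|}q_{|W|}=\xi_0^VS_C^W+q_{|V|}\xi_C^W .
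\]
In the second term, $\xi_C^W$ can be changed to $\xi_0^W$ with an error $O(4^j\varepsilon)$, by symmetry between the ends of the edge.

Every term now contains a factor $\xi_0$ and vanishes under $\nu_0$. We bound its derivative by Eqs.~(\ref{deriv}), (\ref{move}), (\ref{weight}) and (\ref{etaUV}), using H\"older's inequality. Sets of size two in Eq.~(\ref{deriv}) carry the bounded factor $C\theta^2$. They produce an overlap, controlled by Eq.~(\ref{compare}), and corrections with a further factor $\theta$. Larger sets carry a factor $C\theta^4\le K\theta^2$. Each term is thus at most
\[
K4^{n'}\|F\|_{p/(p-1)}\big\{K_0^j[M_p+O(\varepsilon^{1/p})]+\theta L^j{\cal E}_p\big\}+O(4^{n'+j}\varepsilon),
\]
and $\|F\|_{p/(p-1)}\le(L^{n+j+1}{\cal E}_p)^{p-1}$. Summation over the monomials and over $U$ turns $4^{n'}$ into at most $32^n\sum_l(48\theta)^l$. Dividing by $L^{p(n+j)}$, we find
\[
{\cal E}_p^p\le K{\cal E}_p^{p-1}\big[M_p+O(\varepsilon^{1/p})+\theta{\cal E}_p\big]+O(\varepsilon).
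\]
The boundary case $j+1>\sqrt N$ is covered by the last term. For small $\theta$, this proves Eq.~(\ref{Ep}).

From now on only systems of order at most one occur. Consider an average over $n$ replicas containing $k\le3$ factors, each of which is a $\phi$ or a $\xi$, with the $\xi$'s at distinct free cavities. It may also contain a function bounded by $1$ that depends on $S_0$ and symmetrically on the bulk spins. Apply Eq.~(\ref{move}) to the cavities in turn, followed by H\"older's inequality and Eq.~(\ref{Ep}). This gives two rules.

(i) The average is at most $K^n[M_k^k+O(\varepsilon)]$ in absolute value for $k=2,3$, and at most $K^n[M+O(\varepsilon^{1/2})]$ for $k=1$.

(ii) For $k=2$, replacing each $\xi^V$ by $\phi_V$ costs at most $K^n[\theta M^2+O(\varepsilon)]$.

Each derivative in Eq.~(\ref{deriv}) supplies one more factor, and sets of size four or more are suppressed by $\theta^2$. Averages with three factors are negligible by Eq.~(\ref{cubic}). In particular, $\nu_t(\phi_{ab}\phi_{cd})\simeq\nu_0(\phi_{ab}\phi_{cd})\simeq\nu(\phi_{ab}\phi_{cd})$, where the last relation follows by interpolating all $C$ links. The constants in these rules do not involve $\rho$. We fix $\rho$ so large that the rules can be summed over the Taylor series of $g$.

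\section{Scaling of the susceptibility}
\subsection{Sums over one replica index}
Put $\Sigma_a=\sum^*_{b\ne a}\phi_{ab}$, and let $F$ be any single overlap fluctuation $\phi_{ef}$. Under $\nu_1$, the nodes $0$ and $C$ are the ends of a random deleted edge, so they are exchangeable up to $O(s)$. Rule (ii) gives
\[
\nu_1(F\xi_0^{ab})\simeq\nu_1(F\xi_C^{ab})\simeq\nu(F\phi_{ab}).
\]
On the other hand, $\nu_0(F\xi_0^{ab})=0$ and the second derivative in $t$ is negligible. In the first derivative, the coefficient of $\kappa_0^2\nu(F\phi_{cd})$ is $1-q^2$, $q-q^2$ or $\E\mu^4-q^2$, up to $o(1)$, according as $\{c,d\}$ shares two, one or no indices with $\{a,b\}$. Therefore
\[
\kappa_0^{-2}\nu(F\phi_{ab})\simeq\E(1-\mu^2)^2\,\nu(F\phi_{ab})
+\E[\mu^2(1-\mu^2)]\,\nu\big(F(\Sigma_a+\Sigma_b)\big)
+\tfrac12{\rm Var}(\mu^2)\ssum_c\nu(F\Sigma_c).
\]
The first term on the right cancels the left-hand side, since $\alpha=1$. Subtracting the relations for two pairs with a common index shows that all the $\nu(F\Sigma_a)$ agree up to negligible errors. The last term is then negligible, because $\sum_c^*1=0$. Hence
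\begin{equation}
\nu(\phi_{ef}\Sigma_a)\simeq0\qquad\mbox{for all $a$ and all $e\ne f$}.
\label{row}
\end{equation}
This step uses $\E\mu^2(1-\mu^2)>0$, and thus the presence of the field. Taking $a=1$ with $\phi_{12}$ and with $\phi_{23}$, we obtain
\begin{equation}
\nu(\phi_{12}^2)\simeq2\nu(\phi_{12}\phi_{13})\simeq3\nu(\phi_{12}\phi_{34}),
\label{GG}
\end{equation}
as predicted by replica theory \cite{PR}. We also record that
\begin{equation}
\SG/N=\nu(\phi_{12}^2-2\phi_{12}\phi_{13}+\phi_{12}\phi_{34})\le\nu(\phi_{12}^2),
\label{chiB}
\end{equation}
because $\nu(\phi_{12}\phi_{13})\ge\nu(\phi_{12}\phi_{34})\ge0$.

\subsection{Sum rule}
Write $x_i=\langle S_i\rangle$ and $x_i'=\langle S_i\rangle'$, and define
\[
D_i=(x_i'-x_i)^2g(x_i,x_i'),\qquad d(s)=\nu_0\big((x_C'-x_C)^2\big).
\]
By Eq.~(\ref{eigen}), $\nu_0(D_C)=[1+o(1)]\,d$. In terms of replicas, $(x_i'-x_i)^2$ is represented by $(S_i^1-S_i^2)(S_i^{1'}-S_i^3)$. Each further power of $x_i'$ requires a new replica in the first block, and each power of $x_i$ a new block. Every term of the Taylor series gives four monomials of equal degree whose coefficients sum to zero. Thus $D_i$ is a series in the $\xi_i^V$.

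We expand both sides of $\nu_1(D_C)=\nu_1(D_0)+O(s)$ about $t=0$, denoting derivatives in $t$ by dots. On the left, the second derivative is negligible, and Eq.~(\ref{row}) gives
\[
\dot\nu_0(D_C)\simeq\tfrac12\kappa_0^2q\ssum_a\nu\big((\phi_{11'}-\phi_{13}-\phi_{1'2}+\phi_{23})\Sigma_a\big)\simeq0 .
\]

On the right, $\nu_0(D_0)=0$, and the first derivative can be evaluated exactly. When only the link $(0,i)$ is present, $x_0=f(x_i)$ and $x_0'=f(x_i')$ in terms of the bulk magnetizations. The pinned pattern is reweighted by $z(x_i')/z(x_i)$. Equations (\ref{mobius}), (\ref{operator}) and (\ref{eigen}), together with the exchangeability of the cavities, yield
\begin{equation}
\dot\nu_0(D_0)=\nu_0\big((x_C'-x_C)^2({\cal L}g)(x_C,x_C')\big)=(1-\tau)\,\nu_0(D_C).
\label{exact}
\end{equation}

The third derivative is negligible. In the second we may set $g=1$ and retain only sets of size two:
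\[
\ddot\nu_0(D_0)\simeq\kappa_0^4\,\nu\Big(\E\Big[(\sigma^1-\sigma^2)(\sigma^{1'}-\sigma^3)
\Big(\ssum_{\{a,b\}}\sigma^a\sigma^b\phi_{ab}\Big)^2\Big]\Big).
\]
Given $\mu$, the $\sigma^a$ are independent signs of mean $\mu$. Substitute $\sigma^a=\mu+\tilde\sigma^a$. Every term with an explicit $\mu$ contains a factor $\Sigma_a$, and drops out by Eq.~(\ref{row}). In the remaining terms, each index must occur at least twice. The three pairs of indices therefore form a triangle or coincide. The second and third moments of $\tilde\sigma^a$ are $1-\mu^2$ and $-2\mu(1-\mu^2)$, so
\[
\tfrac12\ddot\nu_0(D_0)\simeq\kappa_0^4(T_{11'}-T_{12}),\qquad
T_{ab}=w_1\ssum_{c\ne a,b}\nu(\phi_{ac}\phi_{cb})+w_2\,\nu(\phi_{ab}^2).
\]
Let
\[
A=\nu(\phi_{11'}^2),\quad A'=\nu(\phi_{11'}\phi_{11''}),\quad B=\nu(\phi_{12}^2),\quad B'=\nu(\phi_{12}\phi_{1'2}).
\]
In $T_{11'}$, the index $c$ has weight $n_1-2=-1$ inside the first block and $(n_0-1)n_1=-1$ outside it. In $T_{12}$, it has weight $0$ inside the two blocks and $-2$ outside them. With Eq.~(\ref{GG}), this gives
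\[
T_{11'}=-w_1(A'+B')+w_2A,\qquad T_{12}\simeq-(w_1-w_2)B .
\]
Collecting terms, we reach the sum rule
\begin{equation}
\kappa_0^{-4}\,\tau\,\nu_0(D_C)+(w_1-w_2)A+w_2B\simeq w_1\,[(A-A')+(B-B')].
\label{sumrule}
\end{equation}
By Eq.~(\ref{w}), the terms in $A$ and $B$ on the left add up to at least $cM^2$.

\subsection{Upper bound}
The right-hand side of Eq.~(\ref{sumrule}) measures the fluctuations that survive pinning. Let $m$ and $m'$ be the magnetization vectors of the original model before and after conditioning, and $\chi'$ the conditional covariance matrix. Put
\[
X=N^{-2}\nu(\tr\chi'^2),\qquad[u,v]=N^{-2}\nu(u\cdot\chi'v).
\]
As in Eq.~(\ref{chiB}), $X\le A\le M^2$. Direct evaluation gives
\[
A-A'=X+[m',m'],\qquad B-B'=N^{-2}\nu(\tr\chi\chi')+[m,m].
\]
The trace term is at most $M\sqrt X$ by the Cauchy-Schwarz inequality.

To bound the quadratic forms, we apply Eq.~(\ref{row}) to $\phi_{11'}-\phi_{1'1''}$. Against this function, $\Sigma_1$ acts as $\phi_{11'}+\phi_{11''}-2\phi_{11'''}-\phi_{12}$. The four terms contribute $X+[m',m']$, $0$, $-2[m',m']$ and $-[m',m]$. Thus $[m',m'+m]\simeq X$, and
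\[
3[m',m']+[m,m]=2[m',m'+m]+[m'-m,m'-m]\simeq2X+[m'-m,m'-m].
\]
The quantity $|m'-m|^2/N$ is a conditional average of $\phi_{11'}-2\phi_{12}+\phi_{23}$, so the last bracket is at most $4M\sqrt X$. The right-hand side of Eq.~(\ref{sumrule}) is therefore at most $KM\sqrt X$, up to negligible errors.

Next, $X$ is controlled by the response to further pinning. Adding an unpinned node $j$ to $P$ increases the conditional mean of $x_C'^2$ by $\chi_{Cj}'^2/\chi'_{jj}\ge\chi_{Cj}'^2$, while $\chi'_{Cj}=0$ if $j\in P$. Differentiating with respect to the pinning probabilities gives
\[
\frac{d'(s)}N\ge\frac1N\sum_j\nu_0(\chi_{Cj}'^2)\simeq X .
\]
For the last relation, write $\chi_{Cj}'^2$ with four replicas of one block and use rule (ii). Inserting these bounds in Eq.~(\ref{sumrule}) and absorbing the terms $o(M^2)$, we obtain
\begin{equation}
[1+o(1)]\,\tau\,d(s)+cM^2\le\frac KN\,d'(s)+O(s+1/N),\qquad0\le s\le N^{-1/2}.
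\label{ode}
\end{equation}
Here $d(0)=0$, and $d$ is nondecreasing and bounded. Rule (i) gives $d^2\le KM^2+O(\varepsilon)$. Moreover, $\SG\le NM^2$ for {\em every} $s$, by Eq.~(\ref{chiB}). From here on $C$ is fixed, and all constants may depend on it.

Suppose first that $\tau\ge N^{-1/3}$, and put $s_0=1/(N\tau)$. Equation (\ref{ode}) implies $d'\ge cN\tau d-K(Ns+1)$. Integration from $s_0$ to $N^{-1/2}$ gives
\[
d(s_0)\le Ke^{-cN^{1/6}}+K\int_0^\infty e^{-cN\tau u}\,[N(s_0+u)+1]\,du\le\frac K{N\tau^2}.
\]
Averaging Eq.~(\ref{ode}) over $0\le s\le s_0$, we find
\[
\SG\le K\,[\,d(s_0)/s_0+Ns_0+1\,]\le K/\tau .
\]

Suppose next that $\tau<N^{-1/3}$. Put $\ell=N^{-1/3}+\tau_-$ and $s_0=1/(N\ell)\le\ell^2$. Using the bound on $d^2$ to absorb $\tau_-d$, we have
\begin{equation}
M^2+d^2\le K_1\,(d'/N+\ell^2),\qquad0\le s\le2s_0 ,
\label{riccati}
\end{equation}
for some constant $K_1$. If $d(s_0)^2\ge2K_1\ell^2$, then $d'\ge Nd^2/(2K_1)$ on $[s_0,2s_0]$. Integrating the derivative of $1/d$ then gives $1/d(s_0)\ge Ns_0/(2K_1)$. In either case $d(s_0)\le K\ell$. Averaging Eq.~(\ref{riccati}) over $[0,s_0]$ yields
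\[
\SG\le KN\ell^2\le K(N^{1/3}+N\tau_-^2).
\]
The two cases together prove the upper bound in Eq.~(\ref{main}).

\subsection{Lower bound}
Set $s=0$ and $\bar M=M+N^{-1/2}$. Equations (\ref{GG}) and (\ref{chiB}) give $\SG/N\simeq M^2/3$. Since $\SG$ is bounded away from zero, it follows that
\begin{equation}
\SG\le N\bar M^2\le K\SG .
\label{equiv}
\end{equation}
It remains to bound $\bar M$ from below. In the spirit of Stein's method, we test the cavity equation against a bounded function that varies on the scale of the fluctuations. Define
\[
Z_i=(S_i^1-S_i^2)(S_i^3-S_i^4),\qquad Z=\frac1N\sum_iZ_i,\qquad\Gamma_i=Z_i\,g(x_i,x_i),
\]
and take $F=\sin(Z/\ell)$, where now $\ell=\Lambda\bar M$ with a large constant $\Lambda$. Like $D_i$, the observable $\Gamma_i$ is a series in the $\xi_i^V$. Let $Z^-$ and $F^-$ be obtained by omitting node $0$ from the sum.

Exchangeability gives $\nu_1(F\Gamma_0)=\nu_1(F\Gamma_C)$. Taylor expansion of $F$, with $(N\ell)^{-2}\le1/N$, turns this into
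\begin{equation}
\frac1{N\ell}\,\nu_1\big(\cos(Z^-/\ell)\,Z_0(\Gamma_0-\Gamma_C)\big)
=\nu_1(F^-\Gamma_C)-\nu_1(F^-\Gamma_0)+O(1/N).
\label{stein}
\end{equation}

On the right, $\nu_0(F^-\Gamma_0)=0$. When only the link $(0,i)$ is present, the four bulk replicas are reweighted by $\prod_{a=1}^4[z(S_i^a)/z(x_i)]$, and $S_0^a$ has conditional mean $f(S_i^a)$. By Eq.~(\ref{mobius}), $\Gamma_0$ is then replaced by
\[
Z_i\,\theta^2(1-r^2)^2\,z(x_i)^{-4}\,g(f(x_i),f(x_i)).
\]
Hence $\dot\nu_0(F^-\Gamma_0)=(1-\tau)\nu_0(F^-\Gamma_C)$, as in Eq.~(\ref{exact}). By rule (i), the right-hand side of Eq.~(\ref{stein}) equals
\[
\tau\,\nu_0(F^-\Gamma_C)+O(\bar M^2)=O(|\tau|\bar M+\bar M^2).
\]

On the left, $\|Z^-\|_2=O(\bar M)$, so replacing the cosine by $1$ changes the average by $O(\Lambda^{-2})$. Rule (i) gives $\nu_1(Z_0\Gamma_C)=O(\bar M)$, whereas
\[
\nu_1(Z_0\Gamma_0)=4\,\nu_1\big((1-x_0^2)^2g(x_0,x_0)\big)\ge c .
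\]
Fix $\Lambda$ sufficiently large. Then either $\bar M$ exceeds a positive constant, or the left-hand side of Eq.~(\ref{stein}) is at least $c/(N\bar M)$. In both cases,
\[
N\bar M^2\,(|\tau|+\bar M)\ge c .
\]
If $\bar M\le N^{-1/3}$, this gives $N\bar M^2\ge c/(|\tau|+N^{-1/3})$. If $\bar M>N^{-1/3}$, the same bound is immediate. Together with Eq.~(\ref{equiv}), this completes the proof of Eq.~(\ref{main}). The statement for the overlap follows from Eqs.~(\ref{chiB}) and (\ref{equiv}).

\section{Summary}
We have shown that, on random regular graphs of large fixed connectivity, the spin glass susceptibility in a field is of order $1/\tau$ as the AT line of the Bethe tree is approached from the stable side. It levels off at order $N^{1/3}$ in a window of width $N^{-1/3}$. The exponent $\omega$, which Ref.~\onlinecite{TRK} left open in a field, is therefore $1/3$ for these graphs. The upper bound depends on the inequalities $0<w_2<w_1$, which give the sum rule a definite sign along the entire SK line.

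The result has three limitations. We have not estimated $C_0$, which may depend on the reference point, so the connectivity $C=4$ simulated in Ref.~\onlinecite{TRK} is not covered. We have bounded $N^{-1/3}\SG$ on both sides, but have not proved that it converges to a scaling function. Finally, the two bounds do not match on the unstable side once $|\tau|\gg N^{-1/3}$. An extension to small connectivities would need a substitute for the comparison with the SK model, as well as the Bethe lattice values of the cubic couplings, whose ratio was computed by the cavity method in Ref.~\onlinecite{PRR}.

\end{document}
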